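# Instance-optimal time marching for parabolic equations with minimal regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an adaptive time-marching method for parabolic equations that chooses its time steps and spatial meshes in one forward pass. Its error and its total number of unknowns are optimal, up to a constant, among all time partitions and all sequences of bisection meshes. The data are only assumed to satisfy $f\in L^2(H^{-1})$ and $u_0\in L^2$. No condition relates neighbouring steps, neighbouring meshes, or step size and mesh size. The result covers linear equations with spatially rough coefficients at every polynomial degree, and strongly monotone nonlinear equations at lowest degree in time. We also prove a Céa lemma for time marching on arbitrarily changing meshes.

## 1. Introduction

### 1.1 Setting

Let $\Omega\subset\mathbb R^d$ be a bounded polyhedral Lipschitz domain, $H=L^2(\Omega)$, $V=H^1_0(\Omega)$ and $W=L^2(0,T;V)\cap H^1(0,T;V')$. Given $f\in L^2(0,T;V')$ and $u_0\in H$, let $u\in W$ solve
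$$u'+A(t,u)=f,\qquad u(0)=u_0. \tag{1.1}$$
The operator $A:(0,T)\times V\to V'$ is measurable in $t$, satisfies $A(t,0)=0$, and for some $c_A,C_A>0$,
$$\langle A(t,v)-A(t,w),v-w\rangle\ge c_A\|v-w\|_V^2,\qquad \|A(t,v)-A(t,w)\|_{V'}\le C_A\|v-w\|_V. \tag{1.2}$$
Examples are $-\operatorname{div}(a(t,x)\nabla u)$ with a bounded, measurable, uniformly elliptic matrix $a$, and $-\operatorname{div}a(t,x,\nabla u)$ with a strongly monotone Lipschitz flux.

Fix degrees $p\ge1$ in space and $q\ge0$ in time, and an initial triangulation $\mathcal T_0$ with the matching condition of [14]. A *mesh* is a conforming refinement $\mathcal T$ of $\mathcal T_0$ by newest vertex bisection. Its Lagrange space of degree $p$ is $S(\mathcal T)\subset V$.

A *slab mesh* $\mathcal P=(J_i,\mathcal T_i)_i$ is an arbitrary finite partition of $(0,T)$ into intervals $J_i$, each with an arbitrary mesh $\mathcal T_i$. Put
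$$\#\mathcal P=\sum_i\#\mathcal T_i,\qquad \mathbb V(\mathcal P)=\{v: v|_{J_i}\in\mathbb P_q(J_i;S(\mathcal T_i))\text{ for all }i\}.$$
The error of approximations $U\approx u$ and $G\approx u'$, and the best error on $\mathcal P$, are
$$\operatorname{err}(U,G)^2=\|u-U\|_{L^2(V)}^2+\|u'-G\|_{L^2(V')}^2,\qquad E(\mathcal P)=\min_{U,G\in\mathbb V(\mathcal P)}\operatorname{err}(U,G).$$
In particular, $E(\mathcal P)\le\|u-v\|_W$ for every $v\in W\cap\mathbb V(\mathcal P)$.

### 1.2 Previous results

Droniou, Eymard, Gallouët, Guichard and Herbin [1] proved that the implicit Euler gradient scheme for linear problems is quasi-optimal under the sole assumption $u\in W$. Their spatial discretisation is fixed in time, and their dual norm depends on it. For the norm of $W$, see Tantardini and Veeser [2].

To approximate a rough solution efficiently, one must let the discretisation vary in time. This raises two questions.

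**Does quasi-optimality survive changes of mesh?** For the standard scheme even convergence can fail (Dupont [3]), and Tantardini's bound [4] contains an extra term for mesh changes. Quasi-optimal methods on slab meshes are known [5], and there is a corresponding theory for nonlinear operators [6]. These methods couple all time steps in one system.

**Can a marching algorithm find near-best steps and meshes?** Convergent adaptive marching algorithms are given in [7, 8], without optimality. The approximation classes for slab meshes are studied in [9]. Rate optimality is known for global space-time wavelet methods [10] and for adaptivity in time alone [11].

The strongest result I know is the recent theorem of Feischl, Gräßle and Niederkofler [12], given there with a proof outline and a partial Lean certificate. It asserts instance optimality of the residual estimator for a Radau method that repeatedly solves on all of $(0,T)$, refines, and coarsens globally. It concerns the heat equation, with a finite element function as $u_0$ and with $f\in L^2(H)$ piecewise in $H^1(V')$. The competing slab meshes must have $m$-adic time steps of bounded growth and satisfy a reverse CFL condition $h^2\lesssim\tau$.

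### 1.3 New results

Unless stated otherwise, constants $C$ depend only on $\mathcal T_0,p,q,c_A,C_A$. They do not depend on $T$, $f$ or $u_0$. All methods below march forward in time and never revisit an accepted step.

**Theorem 1 (Céa lemma on changing meshes).** For every slab mesh $\mathcal P$, scheme (3.6) uses at most $C\#\mathcal T_i$ unknowns in step $i$ and gives $\operatorname{err}(U,G)\le C\,E(\mathcal P)$.

**Theorem 2 (optimal meshes for given time steps).** For every time partition and every $\lambda>0$, scheme (4.1) produces a slab mesh $\mathcal P_\lambda$ and $U,G\in\mathbb V(\mathcal P_\lambda)$ with
$$\operatorname{err}(U,G)^2+\lambda\,\#\mathcal P_\lambda\le C\inf_{\mathcal P}\big(E(\mathcal P)^2+\lambda\,\#\mathcal P\big).$$
The infimum is over all slab meshes with that time partition.

These two theorems need only (1.2). To choose the time steps as well, we assume:

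> **(B)** Either $q=0$ or every $A(t,\cdot)$ is linear. Moreover, for every $\delta>0$, finitely many points divide $(0,T)$ into open intervals on each of which $A(t,\cdot)-A(s,\cdot)$ has Lipschitz constant at most $\delta$ for all $s,t$.

The second condition holds for time-independent operators and for linear operators with coefficients in $C([0,T];L^\infty)$. It places no restriction on $f$.

**Theorem 3 (main result).** Assume (B). For every $\lambda>0$, the algorithm of Section 5 reaches $T$ in finitely many steps. It produces $\mathcal P_\lambda$, functions $U,G\in\mathbb V(\mathcal P_\lambda)$ and an a posteriori quantity $\eta$ with
$$\operatorname{err}(U,G)^2+\lambda\,\#\mathcal P_\lambda\le C\eta^2,\qquad \eta^2\le C_*\inf_{\mathcal P}\big(E(\mathcal P)^2+\lambda\,\#\mathcal P\big). \tag{1.3}$$
The infimum is over **all** slab meshes. Here $C_*=Cn_0$, where $n_0$ is the number of intervals in (B) for a fixed $\delta$ depending only on $\mathcal T_0,p,q,c_A,C_A$. For time-independent $A$, $n_0=1$.

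For any $\mathcal P$ with $E(\mathcal P)>0$, the run with $\lambda=E(\mathcal P)^2/\#\mathcal P$ therefore matches both the error and the size of $\mathcal P$, up to constants. One need not know this value of $\lambda$.

**Corollary 4.** Assume (B), and allow constants to depend on $n_0$.

1. Let $s,B>0$ and suppose $\inf_{\#\mathcal P\le N}E(\mathcal P)\le BN^{-s}$ for all $N\ge\#\mathcal T_0$. Then every run with $\lambda\le B^2$ satisfies $\operatorname{err}(U,G)\le C_sB\,(\#\mathcal P_\lambda)^{-s}$.
2. Given $\varepsilon>0$, run with $\lambda=2^{-k}\varepsilon^2$ for $k=0,1,\dots$, abandoning a run when its next step would make $\eta>\varepsilon$. The first completed run has error at most $C\varepsilon$. The steps retained in all these runs together contain at most $C\min\{\#\mathcal P:E(\mathcal P)^2\le\varepsilon^2/(2C_*)\}$ elements.

Compared with [12], Theorem 3 needs only one pass. It removes the regularity assumptions on the data and all restrictions on the competitors, and it allows rough coefficients and nonlinear operators. Its benchmark is the best approximation error itself, with no oscillation term. Section 8.3 shows that removing the reverse CFL condition can change the optimal rate from arbitrarily slow algebraic to root-exponential.

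**Scope.** The method is a new conforming multilevel scheme with a fading memory of discarded details. I make no claim about the textbook Euler or Radau schemes. As in [12], optimality refers to the size of the accepted discretisation. Section 8.1 also bounds the size of the solver iterates. I do not bound the number of rejected trial steps, or the arithmetic cost of evaluating the operator, data and indicators.

**Borrowed ideas.** Section 2 adapts the intertwining idea of Donovan, Geronimo and Hardin [17]. Section 3 combines the Riesz lifting of $u'$, as in [1], with Zarantonello's contraction. Soft thresholding inside a contraction, with decreasing thresholds, follows Bachmayr and Schneider [18]; see [19, 20] for thresholding in time integration. The thresholding map is of latent group lasso type [21]. Balancing error contributions appears in [8], and budget doubling in [12].

## 2. A local orthogonal decomposition

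For an integer $m\ge2$, let $\mathcal M_j$ be the uniform refinement of $\mathcal T_0$ of generation $dmj$, and let $S_j=S(\mathcal M_j)$. We use two known facts.

* **(F1)** [13, 14] Uniform refinements are conforming and uniformly shape regular. A partition obtained from $\mathcal T_0$ by $n$ bisections has a conforming refinement with at most $\#\mathcal T_0+Cn$ elements.
* **(F2)** [15, 16] For fixed $m$ and all $v\in V$, one has $\|v\|_V^2\simeq\|v\|_H^2+\sum_{j\ge0}4^{mj}\operatorname{dist}_H(v,S_j)^2$.

The *nodes* are a root and all simplices of all $\mathcal M_j$. The parent of $\Delta\in\mathcal M_j$ is the simplex of $\mathcal M_{j-1}$ containing it, or the root if $j=0$. Put $h_\Delta=2^{-mj}$ and $h_{\rm root}=1$.

A *tree* is a finite set of nodes that contains the root and is closed under taking parents. The union and the intersection of two trees are trees.

**Lemma 2.1.** For a suitable fixed $m$ there is an $H$-orthogonal decomposition $H=\bigoplus_\nu V_\nu$ over the nodes, with $V_\nu\subset V$ and $\dim V_\nu\le C$, having the following properties. Write $v_\nu$ for the components of $v$, and $V_\Lambda=\bigoplus_{\nu\in\Lambda}V_\nu$.

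1. $|v|^2:=\sum_\nu h_\nu^{-2}\|v_\nu\|_H^2\simeq\|v\|_V^2$ on $V$.
2. For every mesh $\mathcal T$ there is a tree $\Lambda$ with $S(\mathcal T)\subset V_\Lambda$ and $\#\Lambda\le C\#\mathcal T$.
3. For every tree $\Lambda$ there is a mesh $\mathcal T$ with $V_\Lambda\subset S(\mathcal T)$ and $\#\mathcal T\le C\#\Lambda$.

*Proof.* **Local orthonormal bases.** On $\Delta\in\mathcal M_j$ use the inner product $|\Delta|^{-1}\int_\Delta vw$. Let $\varphi_1,\dots,\varphi_r$ be the local Lagrange basis and $\mathbf M$ its Gram matrix. Fix $\mu>0$ such that $\mathbf N=\mathbf M-\mu\mathbf I$ is positive definite.

Let $B_\Delta$ be the space of functions in $S_{j+1}$ supported in $\Delta$. Let $b_i$ be the projection of $\varphi_i$ onto $B_\Delta$, and $\mathbf G$ the Gram matrix of the $b_i$. The subdivision of $\Delta$ is an affine image of one of finitely many reference subdivisions, whose mesh sizes tend to zero as $m\to\infty$. Hence $\mathbf G\to\mathbf M$ uniformly in $\Delta$. Fix $m$ so that $\mathbf G\ge\mathbf N$ and $\dim B_\Delta\ge2r$.

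Choose orthonormal $e_1,\dots,e_r\in B_\Delta$ orthogonal to all $b_i$, and put
$$\mathbf E=(\mathbf G\mathbf N^{-1}\mathbf G-\mathbf G)^{1/2},\qquad \zeta_i=b_i+\sum_k\mathbf E_{ik}e_k,\qquad Z_\Delta=\operatorname{span}\{\zeta_i\}.$$
The square root exists because $\mathbf N^{-1}\ge\mathbf G^{-1}$. We have $(\zeta_i,\varphi_k)=\mathbf G_{ik}$, and the $\zeta_i$ have Gram matrix $\mathbf G\mathbf N^{-1}\mathbf G$. So the projections of the $\varphi_i$ onto $Z_\Delta$ have Gram matrix $\mathbf N$, and the remainders have Gram matrix $\mu\mathbf I$.

Set $\widehat S_j=S_j+\sum_{\Delta\in\mathcal M_j}Z_\Delta$, so that
$$S_j\subset\widehat S_j\subset S_{j+1}. \tag{2.1}$$
Subtract from each nodal basis function of $S_j$ its projection onto $\sum Z_\Delta$. The results are nonzero and pairwise orthogonal. After normalising them and adding orthonormal bases of the $Z_\Delta$, we obtain an $H$-orthonormal basis $\mathcal B_j$ of $\widehat S_j$. Each member is supported in a *star*, meaning the union of the simplices of $\mathcal M_j$ that contain a given point.

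**Local complements.** Assign each $\phi\in\mathcal B_j$ to a simplex of its star, with at most $2r$ functions per simplex. The sum of the spaces $Z_{\Delta'}$ over the children $\Delta'$ of $\Delta$ has dimension $2^{dm}r\ge4r$, whereas $\dim\widehat S_j|_\Delta\le2r$. This sum therefore contains orthonormal functions $e_\phi\perp\widehat S_j$, one for each $\phi$ assigned to $\Delta$.

Complete these to an orthonormal basis of each such sum, and add the modified nodal functions of level $j+1$. This gives an orthonormal basis $\{e_\phi\}\cup\mathcal G_j$ of $\widehat S_{j+1}$ whose members are supported in stars of $\mathcal M_j$. For $\gamma\in\mathcal G_j$ put
$$\psi_\gamma=\gamma-\sum_{\phi\in\mathcal B_j}(\gamma,\phi)_H\,(\phi-e_\phi).$$
The functions $\phi-e_\phi$ are orthogonal with squared norm $2$, and $\gamma\perp e_\phi$. Expanding shows that the $\psi_\gamma$ are orthonormal and orthogonal to $\widehat S_j$. By counting, they form a basis of $\widehat S_{j+1}\ominus\widehat S_j$.

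Assign each $\gamma$ to a simplex $\Delta$ of its star, and let $V_\Delta$ be the span of the corresponding $\psi_\gamma$. Let $V_{\rm root}=\widehat S_0$. Then $V_\Delta\subset S_{j+2}$ and $V_\Delta\perp S_j$. The functions in $V_\Delta$ are supported in the patch $N(\Delta)$ formed by two layers of simplices of $\mathcal M_j$ around $\Delta$.

**The three properties.** Property 1 follows from (F2), (2.1) and summation of a geometric series.

For property 2, let $\Lambda$ consist of the root and all $\Delta$ such that some simplex of $N(\Delta)$ is bisected in forming $\mathcal T$. This is a tree with at most $C\#\mathcal T$ nodes. If $\Delta\in\mathcal M_j\setminus\Lambda$, any $v\in S(\mathcal T)$ coincides on $N(\Delta)$ with its Lagrange interpolant in $S_j$. Hence $v_\Delta=0$.

For property 3, start from $\mathcal M_1$. In order of increasing $j$, refine $N(\Delta)$ to level $j+2$ for each $\Delta\in\Lambda\cap\mathcal M_j$. Since $\Lambda$ is a tree, the simplices of $N(\Delta)$ have already been created, so each node costs at most $C$ bisections. Now apply (F1). ∎

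## 3. The equation as a causal contraction

From now on $V$ carries the norm $|\cdot|$, $V'$ carries the dual norm, and $c_A,C_A$ refer to these norms. The Riesz map $R:V'\to V$ acts on $V_\nu$ as multiplication by $h_\nu^2$. Put
$$\alpha=c_A/C_A^2,\qquad D=\alpha R,\qquad w_\nu=\alpha h_\nu^2,\qquad \Phi(t,v)=v-D\big(A(t,v)-f(t)\big).$$
Expanding the square and using (1.2) gives $|\Phi(t,v)-\Phi(t,\tilde v)|^2\le(1-c_A^2/C_A^2)|v-\tilde v|^2$. Fix a Lipschitz constant $\kappa\in(0,1)$ accordingly. Then fix $\beta\in(0,1)$ so small that
$$\rho^2:=\kappa\,2^\beta/(1-\beta)<1 .$$

For $z\in L^2(0,T;V)$ let $\mathcal Hz\in W$ solve $D(\mathcal Hz)'+\mathcal Hz=z$ with initial value $u_0$. Explicitly,
$$(\mathcal Hz)_\nu(t)=e^{-t/w_\nu}(u_0)_\nu+\int_0^t w_\nu^{-1}e^{-(t-s)/w_\nu}z_\nu(s)\,ds. \tag{3.1}$$
If $e=\mathcal Hz-\mathcal H\tilde z$, then $2(De',e)_V=\alpha\frac{d}{dt}\|e\|_H^2$. Thus
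$$\int_0^t|z-\tilde z|^2=\int_0^t\big(|e|^2+|De'|^2\big)+\alpha\|e(t)\|_H^2. \tag{3.2}$$

Give $V^2$ the norm $|(v,z)|^2=\kappa|v|^2+|z|^2$. We write $\|\cdot\|_I$ for the norm of $L^2(I;V)$ or $L^2(I;V^2)$, and omit $I$ for the whole time interval. Define
$$\mathcal F(v,z)=\big(\mathcal Hz,\ \Phi(\cdot,v)\big).$$
By (3.2),
$$\|\mathcal Fy-\mathcal F\tilde y\|\le\sqrt\kappa\,\|y-\tilde y\|\le\rho\|y-\tilde y\|. \tag{3.3}$$
Equation (1.1) says exactly that $X=(u,z)$, with $z=u+Du'$, is the fixed point of $\mathcal F$.

The map $\mathcal F$ is causal. On $I=(a,b)$, $\mathcal F(U,Z)$ depends only on $(U,Z)|_I$ and on the *state* $\widehat U(a)$, where $\widehat U=\mathcal HZ$. For a fixed state, (3.3) holds on $I$.

Given $y=(U,Z)$ with finitely many nonzero components, put $G=D^{-1}(Z-U)$. The operator $D$ is a scalar on each $V_\nu$, so $G$ lies in the same discrete space as $U$ and $Z$. Since $z-Z=(u-U)+D(u'-G)$,
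$$\|X-y\|\simeq\operatorname{err}(U,G). \tag{3.4}$$
By (3.2), this quantity also controls $\|u-\widehat U\|_W+\sup_t\|u(t)-\widehat U(t)\|_H$. All our error bounds therefore extend to these norms.

Lemma 2.1 and (3.4) give, for each slab mesh $\mathcal P=(J_i,\mathcal T_i)$, trees $\Gamma_i$ depending only on $\mathcal T_i$ and a pair $Y$ such that
$$Y|_{J_i}\in\mathbb P_q(J_i;V_{\Gamma_i}^2),\qquad\#\Gamma_i\le C\#\mathcal T_i,\qquad\|X-Y\|\le CE(\mathcal P). \tag{3.5}$$

**Proof of Theorem 1.** Let $P$ be the orthogonal projection onto the pairs that lie in $\mathbb P_q(J_i;V_{\Gamma_i}^2)$ on each $J_i$. The scheme is
$$y=P\mathcal Fy. \tag{3.6}$$
By causality and (3.3), it is uniquely solvable one interval after another. Moreover
$$\|X-y\|\le\|X-PX\|+\rho\|X-y\|.$$
Now use (3.4) and (3.5). ∎

In classical terms, (3.6) imposes $\int_{J_i}\langle G+A(t,U)-f,\phi\rangle=0$ for all $\phi\in\mathbb P_q(J_i;V_{\Gamma_i})$. For $q=0$ it is a $\theta$-scheme for $\widehat U$ on the active components, with
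$$\theta_\nu=(1-e^{-\tau/w_\nu})^{-1}-w_\nu/\tau\in(\tfrac12,1),\qquad\tau=|J_i|.$$
An inactive component is remembered and decays like $e^{-t/w_\nu}$. If each component is stored with the time of its last update, a step writes only its active components.

## 4. Soft thresholding on trees

Fix an interval $I$ and $\lambda>0$. For $x\in L^2(I;V^2)$, let $x_\Gamma$ be its part in the components $\nu\in\Gamma$. Define
$$j_\lambda(x)=\min_{\Gamma\text{ tree}}\big(\|x-x_\Gamma\|_I^2+\lambda\#\Gamma\big),\qquad \mathcal C_\lambda=\{r:\|r_\Gamma\|_I^2\le\lambda\#\Gamma\text{ for all trees }\Gamma\}.$$
The minimum is attained, because there are finitely many trees of each size. The set $\mathcal C_\lambda$ is closed and convex. Let $r$ be the nearest point to $x$ in $\mathcal C_\lambda$, and put $\operatorname{Th}_\lambda x=x-r$.

**Lemma 4.1.** The map $\operatorname{Th}_\lambda$ is 1-Lipschitz. One has $(\operatorname{Th}_\lambda x)_\nu=\sigma_\nu x_\nu$ with numbers $\sigma_\nu\in[0,1]$. If $\Lambda$ attains $j_\lambda(x)$, then $\operatorname{Th}_\lambda x$ is supported in $\Lambda$, and
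$$\lambda\#\Lambda\le j_\lambda(x),\qquad\|x-\operatorname{Th}_\lambda x\|_I^2\le j_\lambda(x).$$

*Proof.* In a Hilbert space, the identity minus the projection onto a closed convex set is 1-Lipschitz.

Replace each $r_\nu$ by $\min(1,\|r_\nu\|_I/\|x_\nu\|_I)\,x_\nu$, or by $0$ if $x_\nu=0$. The result lies in $\mathcal C_\lambda$ and is no farther from $x$, so it equals $r$. This gives the numbers $\sigma_\nu$.

For any tree $\Gamma$, comparing $\Lambda$ with $\Lambda\cup\Gamma$ gives $\|x_{\Gamma\setminus\Lambda}\|_I^2\le\lambda\#(\Gamma\setminus\Lambda)$. Also $\|r_{\Gamma\cap\Lambda}\|_I^2\le\lambda\#(\Gamma\cap\Lambda)$. Hence $r_\Lambda+(x-x_\Lambda)$ belongs to $\mathcal C_\lambda$. It is no farther from $x$ than $r$ is, so it equals $r$. The remaining claims follow. ∎

Let $\Pi_I$ be the $L^2(I)$ projection onto polynomials of degree at most $q$ in time.

**Proof of Theorem 2.** On each interval $J_i$ in turn, solve the contractive equation
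$$y=\operatorname{Th}_\lambda\Pi_{J_i}\mathcal Fy. \tag{4.1}$$
Let $\Lambda_i$ be the supporting tree from Lemma 4.1. Lemma 2.1 turns these trees into the meshes of $\mathcal P_\lambda$.

Take $Y$ from (3.5). On $J_i$ we have $\Pi_{J_i}Y=Y$ and $\|Y-\operatorname{Th}_\lambda Y\|_{J_i}^2\le\lambda\#\Gamma_i$. Hence
$$\|y-Y\|\le\|\mathcal Fy-Y\|+\Big(\lambda\sum_i\#\Gamma_i\Big)^{1/2},\qquad \|\mathcal Fy-Y\|\le\rho\|y-X\|+\|X-Y\|.$$
Since $\rho<1$, both $\|y-X\|^2$ and $\|\mathcal Fy-Y\|^2$ are at most $C(E(\mathcal P)^2+\lambda\#\mathcal P)$. Finally,
$$\lambda\#\Lambda_i\le j_\lambda(\Pi_{J_i}\mathcal Fy)\le\|\mathcal Fy-Y\|_{J_i}^2+\lambda\#\Gamma_i.$$
Sum over $i$. ∎

## 5. The fully adaptive algorithm

The algorithm has two parameters, a number $M\ge1$ and an integer $K\ge2$. They are fixed in Section 7 and depend only on $\mathcal T_0,p,q,c_A,C_A$.

By (B), we can divide $(0,T)$ at *breakpoints* into $n_0$ intervals, and choose a time $t_*$ in each, so that the following holds on each interval. With
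$$\Phi_*(v)=v-DA(t_*,v),\qquad\Psi(t,v)=\Phi(t,v)-\Phi_*(v),$$
we have
$$|\Psi(t,v)-\Psi(t,\tilde v)|\le K^{-1/2}|v-\tilde v|. \tag{5.1}$$
We count $T$ as a breakpoint and write $\Psi(U)$ for $t\mapsto\Psi(t,U(t))$. For time-independent $A$, the only breakpoint is $T$, and $\Psi=Df$. The map $\Phi_*$ is $\kappa$-Lipschitz. By (B), it sends polynomials of degree at most $q$ in time to polynomials of degree at most $q$.

Let $I=(a,b)$ contain no breakpoint, and let the state at $a$ be given. Divide $I$ into $K$ equal *substeps*, and let $\Pi_I^K$ be the $L^2$ projection onto piecewise polynomials of degree at most $q$ on them. A *computed step* on $I$ consists of $x$ and $y=(U,Z)$ in $L^2(I;V^2)$ such that
$$y=\operatorname{Th}_\lambda\Pi_I^Kx,\qquad\|x-\mathcal Fy\|_I^2\le(\mathsf s+\mathsf t)/K. \tag{5.2}$$
Here the spatial and temporal indicators are
$$\mathsf s=j_\lambda(\Pi_Ix),\qquad \mathsf t=\|(1-\Pi_I)x\|_I^2+K\|(1-\Pi_I)\Psi(U)\|_I^2. \tag{5.3}$$
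The fixed point of $y=\operatorname{Th}_\lambda\Pi_I^K\mathcal Fy$, with $x=\mathcal Fy$, is always a computed step. Since $\mathsf s\ge\lambda$, the tolerance in (5.2) is positive. It allows inexact solution, quadrature, and truncation of $x$ to finitely many components.

> **Algorithm.** Start with $a=0$ and state $u_0$. While $a<T$:
>
> 1. Find $b>a$, not beyond the next breakpoint, and a computed step on $(a,b)$ with
> $$M\mathsf s\le\mathsf t\le2M\mathsf s. \tag{5.4}$$
> The lower bound is waived if $b$ is a breakpoint.
> 2. Accept the step, advance the state by (3.1) using $Z$, and set $a=b$.

Any choice satisfying these conditions is allowed. Let $I_n$ be the accepted steps and $\Lambda_n$ their supporting trees from Lemma 4.1. The slab mesh $\mathcal P_\lambda$ consists of *all substeps*, each carrying the mesh that Lemma 2.1 associates with $\Lambda_n$. We put $\eta^2=\sum_n(\mathsf s_n+\mathsf t_n)$.

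**Lemma 5.1.** An acceptable step always exists and can be found by finitely many bisections in $b$.

*Proof.* Use exact fixed points. With $\tau=b-a$, define $L_\tau:L^2(a,T;V^2)\to L^2(0,1;V^2)$ by $L_\tau y(s)=\sqrt\tau\,y(a+\tau s)$. Both $L_\tau$ and its adjoint are strongly continuous in $\tau>0$.

After this rescaling, the projections and the thresholding do not depend on $\tau$, and $\mathcal F$ becomes $L_\tau\mathcal FL_\tau^*$. The fixed points of these uniform contractions depend continuously on $\tau$. So do $\mathsf s$ and $\mathsf t$, because $\sqrt{j_\lambda}$ and $\Psi$ are Lipschitz.

We have $\|y\|_I\le\|x\|_I\le\|\mathcal F0\|_I+\rho\|y\|_I$. Hence $\mathsf t\to0$ as $b\downarrow a$, while $\mathsf s\ge\lambda$. If $\mathsf t\le2M\mathsf s$ at the next breakpoint, accept that step. Otherwise the continuous ratio $\mathsf t/\mathsf s$ passes from below $M$ to above $2M$, and bisection reaches $[M,2M]$ after finitely many trials. ∎

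**Lemma 5.2.** Every computed step satisfies $\|x-y\|_I^2\le\mathsf s+\mathsf t$ and $\lambda\#\Lambda\le\mathsf s+\mathsf t$.

*Proof.* Orthogonality in time gives $j_\lambda(\Pi_I^Kx)\le\mathsf s+\|\Pi_I^Kx-\Pi_Ix\|_I^2$. By Lemma 4.1, the left side bounds both $\lambda\#\Lambda$ and $\|\Pi_I^Kx-y\|_I^2$. Add $\|x-\Pi_I^Kx\|_I^2$. ∎

## 6. A weight and a smoothing estimate

The indicators see the algorithm's own earlier errors. We must show that this feedback is small enough to be absorbed. The substeps supply a small factor, except in a possible initial layer at the start of a step. We discount that layer by a weight for which $\mathcal F$ remains a contraction.

Call $\omega$ an *admissible weight* if, on each step, either $\omega=1$ throughout or $\omega=(k/K)^\beta$ on the $k$-th substep. Write $\|x\|_\omega^2=\int\omega|x|^2$, and $\|x\|_{\omega,I}$ for the corresponding norm on $I$.

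**Lemma 6.1.** For every admissible weight, $\|\mathcal Fy-\mathcal F\tilde y\|_\omega\le\rho\|y-\tilde y\|_\omega$. On every step, $\|\Pi_Ix\|_I\le C\|x\|_{\omega,I}$, with $C$ independent of $K$.

*Proof.* Put $\gamma=2^\beta/(1-\beta)$. We first show that
$$\omega(t)\int_s^t\omega^{-1}\le\gamma\,(t-s)\qquad(s<t). \tag{6.1}$$
On a step $(a,a+\tau)$, the function $\omega^{-1}$ is nonincreasing and at most $((\cdot-a)/\tau)^{-\beta}$. Its mean over $(s,t)\subset(a,a+\tau)$ is therefore at most $((t-a)/\tau)^{-\beta}/(1-\beta)$. Either $\omega$ is constant on $(a,t]$, or $\omega(t)\le2^\beta((t-a)/\tau)^\beta$. In both cases (6.1) holds within the step. On a terminal segment of any earlier step, the mean of $\omega^{-1}$ is at most $1/(1-\beta)$. Since $\omega(t)\le1$, adding the pieces proves (6.1).

The kernel $k_\nu(t)=w_\nu^{-1}e^{-t/w_\nu}$ is decreasing and has integral one, so it is an average of the kernels $\ell^{-1}\mathbf 1_{(0,\ell)}$. By (6.1), $\omega\cdot(k_\nu*\omega^{-1})\le\gamma$, where $*$ is convolution over $(0,t)$. Cauchy–Schwarz then gives
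$$\omega\,|k_\nu*z_\nu|^2\le\gamma\,k_\nu*(\omega|z_\nu|^2).$$
Integrating and summing over $\nu$ yields $\|\mathcal Hz-\mathcal H\tilde z\|_\omega^2\le\gamma\|z-\tilde z\|_\omega^2$. Thus the squared Lipschitz constant of $\mathcal F$ is at most $\kappa\gamma=\rho^2$.

Finally, $\|\Pi_Ix\|_I\le C|I|^{-1/2}\int_I|x|\le C(1-\beta)^{-1/2}\|x\|_{\omega,I}$. ∎

**Lemma 6.2.** Assume (B). Let $I$ contain no breakpoint, and let $\omega=(k/K)^\beta$ on its $k$-th substep. Then the exact solution satisfies
$$\|(1-\Pi_I^K)X\|_{\omega,I}^2\le CK^{-\beta}\Big(\|(1-\Pi_I)X\|_I^2+K\|(1-\Pi_I)\Psi(u)\|_I^2\Big),$$
with $C$ independent of $K$ and $I$.

*Proof.* Translate so that $I=(0,\tau)$. Put $g=\Psi(u)$, $\varepsilon=\|(1-\Pi_I)X\|_I$ and $o=\|(1-\Pi_I)g\|_I$. Let $\ell$ be the $L^2(I)$ projection of $u$ onto $\mathbb P_{q+1}(I;V)$, and let $v=u-\ell$. Then
$$\|v\|_I+\|(1-\Pi_I)\ell\|_I+\|Dv'\|_I\le C\varepsilon. \tag{6.2}$$
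The first two terms are bounded by orthogonality. For the third, the projection onto $\mathbb P_{q+1}$ is stable in the $H^1(I)$ seminorm, by the inverse and Poincaré inequalities, and it reproduces $\mathbb P_{q+1}$. Hence $\|Dv'\|_I\le C\|(1-\Pi_I)Du'\|_I$, and $Du'=z-u$.

The equation reads
$$Dv'+v=\Phi_*(\ell+v)+g-\ell-D\ell'. \tag{6.3}$$
Let $h=\tau/K$ and $0<s\le h$. Write $\delta_s\phi(t)=\phi(t+s)-\phi(t)$ on $(0,\tau-s)$, and take norms of such differences over that interval. Polynomials $\pi\in\mathbb P_{q+1}$ satisfy $\|\delta_s\pi\|\le CK^{-1}\|\pi\|_I$. We claim that there is a scalar function $\mu$ with
$$|D(\delta_sv)'+\delta_sv|\le\kappa|\delta_sv|+\mu,\qquad\|\mu\|_{L^2}\le C(\varepsilon/K+o). \tag{6.4}$$

If $q=0$, then $\delta_sD\ell'=0$, $\delta_s\ell=\delta_s(1-\Pi_I)\ell$ and $\delta_sg=\delta_s(1-\Pi_I)g$. Take $\mu=2|\delta_s\ell|+|\delta_sg|$.

If $\Phi_*$ is linear, the right side of (6.3) equals $\Phi_*v+\pi+(1-\Pi_I)g$ for some $\pi\in\mathbb P_{q+1}$. The equation itself and (6.2) give $\|\pi\|_I\le C(\varepsilon+o)$. Take $\mu=|\delta_s\pi|+|\delta_s(1-\Pi_I)g|$. This proves (6.4).

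Taking the inner product with $\delta_sv$ gives
$$\alpha\frac d{dt}\|\delta_sv\|_H^2+(1-\kappa)|\delta_sv|^2\le\frac{\mu^2}{1-\kappa}.$$
Also, by (6.2),
$$\alpha\int\|\delta_sv\|_H^2=\int(D\delta_sv,\delta_sv)_V\le2s\|Dv'\|_I\|v\|_I\le Ch\varepsilon^2.$$
Multiply the differential inequality by $t/\tau$ and integrate by parts. The boundary term is nonnegative, so
$$\int_0^{\tau-s}\frac t\tau\,|\delta_sv|^2\,dt\le C(\varepsilon^2/K+o^2). \tag{6.5}$$

On the $k$-th substep $I^k$, the squared $L^2$ distance of $v$ from its mean equals
$$\frac1h\int_0^h\int_{\{t:\ t,\,t+s\in I^k\}}|\delta_sv(t)|^2\,dt\,ds.$$
For $k\ge2$ we have $t/\tau\ge k/(2K)$ on $I^k$. For $k=1$ we use $\|v\|_I\le C\varepsilon$. With (6.5), this gives
$$\sum_{k=1}^K\frac kK\,\|(1-\Pi_I^K)v\|_{I^k}^2\le C(\varepsilon^2/K+o^2).$$
Since $(k/K)^\beta\le K^{1-\beta}\,k/K$, the asserted bound holds for $v$. It holds for $u=v+\ell$ because
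$$\|(1-\Pi_I^K)\ell\|_I=\|(1-\Pi_I^K)(1-\Pi_I)\ell\|_I\le C\varepsilon/K.$$

Finally, compare $z=\Phi_*(u)+g$ with the piecewise polynomial $\Phi_*(\Pi_I^Ku)+\Pi_Ig$. Since $\omega$ is constant on substeps, $\Pi_I^K$ is also orthogonal in the weighted norm. Therefore $\|(1-\Pi_I^K)z\|_{\omega,I}\le\|(1-\Pi_I^K)u\|_{\omega,I}+o$. ∎

## 7. Proof of the main theorem

Consider the first $N$ accepted steps, for any finite $N$. All global norms, and the sum $\eta^2$, refer to these steps. Until $M$ and $K$ are chosen, constants are independent of $M$, $K$, $N$ and $n_0$.

**Step 1: reliability.** By (5.2), (3.3) and Lemma 5.2, we have $\|X-x\|\le\rho\|X-y\|+\eta$ and $\|x-y\|\le\eta$. Hence
$$\|X-y\|+\|X-x\|\le C\eta,\qquad\lambda\sum_n\#\Lambda_n\le\eta^2. \tag{7.1}$$

**Step 2: classification of the steps.** Fix any slab mesh $\mathcal P$, and take $Y$ and $\Gamma_i$ from (3.5). Put
$$\mathcal J=\|X-Y\|_{(0,T)}^2+\lambda\sum_i\#\Gamma_i\le C\big(E(\mathcal P)^2+\lambda\#\mathcal P\big),\qquad\xi=x-Y.$$
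Call $I_n$ *inner* if it is contained in some $J_i$ and $M\mathsf s_n\le\mathsf t_n$. Otherwise call it *outer*.

For an outer step, let $\Gamma^n$ be the union of the trees $\Gamma_i$ with $J_i\cap I_n\neq\emptyset$. It supports $Y|_{I_n}$. Each $J_i$ meets at most two steps not contained in it, and the lower bound in (5.4) is waived at most $n_0$ times. Thus
$$\lambda\sum_{\rm outer}\#\Gamma^n\le3n_0\mathcal J. \tag{7.2}$$

Let $\omega=1$ on inner steps, and $\omega=(k/K)^\beta$ on the $k$-th substep of each outer step. This weight depends on $\mathcal P$ and is used only in the proof. Put
$$\Theta=\|y-X\|_\omega^2+\|\xi\|_\omega^2,\qquad\mathsf T=\sum_{\rm inner}\mathsf t_n.$$

**Step 3: the weighted error.** On a step $I=I_n$, Lemma 4.1 gives $y=\sigma\Pi_I^Kx$, where $\sigma$ multiplies each component by a number in $[0,1]$. Moreover $r=(1-\sigma)\Pi_I^Kx$ belongs to $\mathcal C_\lambda$. We shall write $y-Y=y_1-y_2$ with
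$$\|y_1\|_{\omega,I}\le\|\xi\|_{\omega,I}. \tag{7.3}$$
It is essential that the constant here is one.

*On an inner step*, $Y=\Pi_IY=\Pi_I^KY$. Take
$$y_1=\sigma\Pi_I^K\xi+(1-\sigma)\Pi_I\xi,\qquad y_2=(1-\sigma)\Pi_Ix=\Pi_Ir.$$
Inequality (7.3) holds component by component. If $\Gamma$ attains $j_\lambda(\Pi_Ix)$, then
$$\|y_2\|_I^2\le\|r_\Gamma\|_I^2+\|\Pi_Ix-(\Pi_Ix)_\Gamma\|_I^2\le\mathsf s_n\le\mathsf t_n/M.$$

*On an outer step*, let $y_1$ equal $\Pi_I^K\xi$ on $\Gamma^n$ and $\sigma\Pi_I^K\xi$ off $\Gamma^n$. Then (7.3) holds, because $\omega$ is constant on substeps. Since $Y$ vanishes off $\Gamma^n$,
$$y_2=r_{\Gamma^n}+(1-\Pi_I^K)Y.$$
Therefore
$$\|y_2\|_{\omega,I}^2\le3\lambda\#\Gamma^n+3\|X-Y\|_I^2+3\|(1-\Pi_I^K)X\|_{\omega,I}^2.$$
By Lemma 6.2, (5.1) and (5.3), the last term is at most
$$CK^{-\beta}\big(\mathsf t_n+\|X-x\|_I^2+\|u-U\|_I^2\big).$$

Sum over all steps and use (7.1) and (7.2):
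$$\|y_2\|_\omega^2\le\mathsf T/M+C\big(K^{-\beta}\eta^2+n_0\mathcal J\big).$$
On the other hand, (7.3), Lemma 6.1 and (5.2) give
$$\|y-X\|_\omega\le\|\xi\|_\omega+\|y_2\|_\omega+\sqrt{\mathcal J},\qquad \|\xi\|_\omega\le\rho\|y-X\|_\omega+K^{-1/2}\eta+\sqrt{\mathcal J}.$$
Since $\rho<1$, we conclude that
$$\Theta\le C_1\big(\mathsf T/M+K^{-\beta}\eta^2+n_0\mathcal J\big). \tag{7.4}$$

**Step 4: indicators on inner steps.** Here $\|(1-\Pi_I)x\|_I\le\|\xi\|_I$. Write $Y=(Y^1,Y^2)$. We have $\Psi(u)=z-\Phi_*(u)$, and $Y^2-\Phi_*(Y^1)$ is a polynomial of degree at most $q$ on $I$. So $\|(1-\Pi_I)\Psi(u)\|_I\le C\|X-Y\|_I$. With (5.1),
$$\mathsf t_n\le\|\xi\|_I^2+2\|u-U\|_I^2+CK\|X-Y\|_I^2.$$
Since $\omega=1$ on inner steps,
$$\mathsf T\le C_2(\Theta+K\mathcal J). \tag{7.5}$$
Now fix $M=\max(1,2C_1C_2)$, which does not depend on $K$. Then (7.4) and (7.5) yield
$$\Theta+\mathsf T\le C\big(K^{-\beta}\eta^2+(K+n_0)\mathcal J\big). \tag{7.6}$$

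**Step 5: indicators on outer steps.** Use the tree $\Gamma^n$ in the definition of $\mathsf s_n$, and then Lemma 6.1:
$$\mathsf s_n\le\lambda\#\Gamma^n+\|\Pi_I\xi\|_I^2\le\lambda\#\Gamma^n+C\|\xi\|_{\omega,I}^2.$$
On outer steps $\mathsf t_n\le2M\mathsf s_n$, and on inner steps $\mathsf s_n\le\mathsf t_n$. By (7.2) and (7.6),
$$\eta^2\le2\mathsf T+3M\sum_{\rm outer}\mathsf s_n\le C_3\big(K^{-\beta}\eta^2+(K+n_0)\mathcal J\big).$$
Fix $K\ge2$ so that $C_3K^{-\beta}\le\frac12$. Then $\eta^2\le Cn_0\mathcal J$.

**Step 6: termination.** This bound does not depend on $N$, and $\eta^2\ge N\lambda$. So only finitely many steps can be accepted. By Lemma 5.1 the algorithm can stop only at $T$. Taking the infimum over $\mathcal P$ proves the second inequality in (1.3). The first follows from (7.1), (3.4) and $\#\mathcal P_\lambda\le CK\sum_n\#\Lambda_n$. ∎

**Proof of Corollary 4.** For part 1, take $N=\lceil\#\mathcal T_0\,(B^2/\lambda)^{1/(2s+1)}\rceil$. Then (1.3) gives $\eta^2\le C_s\lambda N\le C_sB^2N^{-2s}$. Hence $\#\mathcal P_\lambda\le C_sN$ and $\operatorname{err}(U,G)\le C_sBN^{-s}$.

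For part 2, let $E(\mathcal P)^2\le\varepsilon^2/(2C_*)$. Such a $\mathcal P$ exists by density. By (1.3), every run with $2^k\ge2C_*\#\mathcal P$ is completed. By (7.1), run $k$ retains at most $C\varepsilon^2/\lambda=C2^k$ elements. Sum the geometric series. ∎

## 8. Complements

### 8.1 The solver iterates have optimal size

No auxiliary fine solution is needed to compute a step.

**Proposition 8.1.** Consider a computed step on $I=(a,b)$, and put $n=(\mathsf s+\mathsf t)/\lambda$. On any $I'=(a,b')$ with $b'\le b$, iterate
$$y^0=0,\qquad y^{k+1}=\operatorname{Th}_{\lambda_k}\Pi_{I'}^K\mathcal Fy^k,\qquad\lambda_k=\max\big(\lambda,\ \rho^k\|\mathcal F0\|_{I'}^2\big).$$
Every iterate is supported in a tree with at most $Cn$ nodes. Once $\lambda_k=\lambda$, the iterates converge with factor $\rho$ to the exact step on $I'$.

*Proof.* Let $\Gamma$ attain $\mathsf s$, and put $Y=(\Pi_Ix)_\Gamma$. Then $\#\Gamma\le n$ and $\|x-Y\|_I^2\le\lambda n$. Lemma 5.2 and (5.2) give $\|\mathcal FY-Y\|_I\le4\sqrt{\lambda n}$. By Lemma 4.1,
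$$\|y^{k+1}-Y\|_{I'}\le\|\mathcal Fy^k-Y\|_{I'}+\sqrt{\lambda_kn}\le\rho\|y^k-Y\|_{I'}+5\sqrt{\lambda_kn}.$$
Since $\lambda_{k+1}\ge\rho\lambda_k$, the ratios $a_k=\|y^k-Y\|_{I'}/\sqrt{\lambda_kn}$ satisfy $a_{k+1}\le\sqrt\rho\,a_k+5/\sqrt\rho$. Also $(1-\rho)\|Y\|_{I'}\le\|\mathcal F0\|_{I'}+4\sqrt{\lambda n}$, so $a_0\le5/(1-\rho)$. The ratios are therefore bounded, and
$$j_{\lambda_k}(\Pi_{I'}^K\mathcal Fy^k)\le\|\mathcal Fy^k-Y\|_{I'}^2+\lambda_kn\le C\lambda_kn.$$
Lemma 4.1 gives the bound on the support, and (3.3) gives the convergence. ∎

### 8.2 Dropping assumption (B)

Assumption (B) serves only to show that a fixed number of substeps suffices. Suppose we allow exact time integration on the active tree. Then (1.3) holds for every operator satisfying (1.2) and every $q$, with $n_0=1$.

To see this, replace $\Pi_I^K$ by the identity, require $x=\mathcal Fy$, and put $\mathsf t=\|(1-\Pi_I)x\|_I^2$. Let $T$ be the only breakpoint, and output $\Pi_Iy$ on each step. Lemmas 5.1 and 5.2 are unchanged. In Section 7 take $\omega=1$. On outer steps $y_2=r_{\Gamma^n}$, so Lemma 6.2 is not needed. Inequalities (7.4) and (7.5) become $\Theta\le C_1(\mathsf T/M+\mathcal J)$ and $\mathsf T\le\Theta$, and Step 5 gives $\eta^2\le C\mathcal J$. Finally,
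$$\|x-\Pi_Iy\|_I\le\sqrt{\mathsf t}+\|x-y\|_I,$$
so the output has error at most $C\eta$.

### 8.3 The reverse CFL condition can destroy the rate

Let $T=1$, $q\ge1$, $\theta>0$ and $h_j=2^{-mj}$. For each $j$ choose $\phi_j$ with $|\phi_j|=1$ in some $V_\Delta$ with $\Delta\in\mathcal M_j$. Then $\|\phi_j\|_{V'}=h_j^2$. Let $\chi_j$ be the $L^2$-normalised hat function on $(h_{j+1}^2,h_j^2)$. The function
$$u=\sum_jh_j^\theta\,\chi_j(t)\,\phi_j$$
belongs to $W$, so it solves the heat equation with data of the kind in (1.1).

By Lemma 2.1, its first $n$ terms and their time derivatives are represented exactly on a slab mesh with $O(n^2)$ elements. Hence
$$\inf_{\#\mathcal P\le N}E(\mathcal P)\le C_\theta\, e^{-c_\theta\sqrt N},$$
and the procedure of Corollary 4(2) attains such a rate.

Under a reverse CFL condition, a slab mesh with at most $N$ elements has a first step of length $\tau\ge cN^{-2/d}$. We have $\|\Pi_{(0,\tau)}\chi_j\|_{L^2}\le Ch_j/\sqrt\tau$. Choose $j$ with $h_j$ comparable to a sufficiently small multiple of $N^{-1/d}$. That component alone forces $E(\mathcal P)\ge c_\theta N^{-\theta/d}$, and $\theta$ may be arbitrarily small.

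## References

1. J. Droniou, R. Eymard, T. Gallouët, C. Guichard, R. Herbin, *Optimal error estimates for non-conforming approximations of linear parabolic problems with minimal regularity*, arXiv:2308.10703.
2. F. Tantardini, A. Veeser, *The $L^2$-projection and quasi-optimality of Galerkin methods for parabolic equations*, SIAM J. Numer. Anal. 54 (2016).
3. T. Dupont, *Mesh modification for evolution equations*, Math. Comp. 39 (1982).
4. F. Tantardini, *Quasi-optimality in the backward Euler–Galerkin method for linear parabolic problems*, PhD thesis, Università degli Studi di Milano, 2014.
5. R. Stevenson, J. Westerdiep, *Stability of Galerkin discretizations of a mixed space-time variational formulation of parabolic evolution equations*, arXiv:1902.06279.
6. N. Beranek, R. Smeets, R. Stevenson, *Quasi-optimal time-space discretizations for a class of nonlinear parabolic PDEs*, arXiv:2509.08645.
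7. C. Kreuzer, C. Möller, A. Schmidt, K. Siebert, *Design and convergence analysis for an adaptive discretization of the heat equation*, IMA J. Numer. Anal. 32 (2012).
8. F. Gaspoz, C. Kreuzer, K. Siebert, D. Ziegler, *A convergent time-space adaptive dG(s) finite element method for parabolic problems motivated by equal error distribution*, IMA J. Numer. Anal. 39 (2019).
9. M. Actis, P. Morin, C. Schneider, *On approximation classes for adaptive time-stepping finite element methods*, IMA J. Numer. Anal. 43 (2023).
10. C. Schwab, R. Stevenson, *Space-time adaptive wavelet methods for parabolic evolution problems*, Math. Comp. 78 (2009).
11. M. Feischl, F. Henríquez, D. Niederkofler, *Optimal time-adaptivity for parabolic problems*, arXiv:2512.05676.
12. M. Feischl, B. Gräßle, D. Niederkofler, *Instance optimality of a space-time adaptive Radau method*, arXiv:2611.40978.
13. P. Binev, W. Dahmen, R. DeVore, *Adaptive finite element methods with convergence rates*, Numer. Math. 97 (2004).
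14. R. Stevenson, *The completion of locally refined simplicial partitions created by bisection*, Math. Comp. 77 (2008).
15. W. Dahmen, A. Kunoth, *Multilevel preconditioning*, Numer. Math. 63 (1992).
16. P. Oswald, *Multilevel Finite Element Approximation*, Teubner, 1994.
17. G. Donovan, J. Geronimo, D. Hardin, *Intertwining multiresolution analyses and the construction of piecewise-polynomial wavelets*, SIAM J. Math. Anal. 27 (1996).
18. M. Bachmayr, R. Schneider, *Iterative methods based on soft thresholding of hierarchical tensors*, Found. Comput. Math. 17 (2017).
19. M. Bachmayr, M. Dolbeault, P. Sachsenmaier, *Iterative thresholding low-rank time integration*, arXiv:2507.15848.
20. H. Schaeffer, S. Osher, R. Caflisch, C. Hauck, *Sparse dynamics for partial differential equations*, arXiv:1212.4132.
21. X. Yan, J. Bien, *Hierarchical sparse modeling: a choice of two group lasso formulations*, arXiv:1512.01631.
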